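# Universal fluctuations of the directed polymer at the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the directed polymer on $\mathbb Z^d$, $d\ge3$, at its critical inverse temperature. Diffusive spatial averages of the partition function are shown to fluctuate on the scale $(\log n)^{-2d/(d+2)}$. Their limit law is given by the heat equation with additive stable noise of index $1+2/d$. The intensity of the noise is explicit and does not depend on the law of the environment. We also determine the tail of the partition function at finite time, and prove that its moment of order $1+2/d$ is asymptotic to a multiple of $\log n$.

## 1. Introduction

In dimension $d\ge3$ the normalized partition function $W_n$ of the directed polymer has a positive limit below a critical inverse temperature $\beta_c$, and tends to zero above it [5]. In the first regime, called weak disorder, its spatial averages converge to a constant, and one asks for their fluctuations. In the $L^2$ region these are Gaussian and of order $n^{-(d-2)/4}$ [9, 6, 18]. Beyond that region they are of order $n^{-\xi+o(1)}$, where $\xi=\frac d2-\frac{d+2}{2p^*}$ and $p^*$ is the tail exponent of $\lim W_n$. This is due to Junk [11] and Junk and Lacoin [13], who leave open the exact order and the scaling limit.

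The critical point is a borderline case. Weak disorder still holds there and $p^*=1+2/d$ [12, 14], so $\xi=0$. The results above then say only that the fluctuations vanish more slowly than every power of $n$. Junk and Lacoin [13] ask what distinguishes $\beta_c$ from the rest of the weak disorder phase. They also conjectured that $\mathbb EW_n^{1+2/d}=n^{o(1)}$ at $\beta_c$, and related this to the smoothness of the transition, since proved by Lacoin [17]. A local limit theorem valid at $\beta_c$ was obtained recently in [15]. Here we find the order and the limit law of the critical fluctuations, and the exact growth of the critical moment.

Our approach resembles the method by which Barral, Kupiainen, Nikula, Saksman and Webb [1], following Buraczewski [2], found the tail of critical multiplicative chaos. They treat the total mass as the fixed point of a smoothing transform with dependent terms. A Peyrière measure turns this into a Poisson equation for the tail, and a Liouville theorem identifies the solution at infinity.

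The partition function is also such a fixed point, but its terms are too strongly dependent for a scalar equation. We pose an analogous equation on the space of initial measures and prove the Liouville theorem there. A Peyrière measure of second order then yields a differential equation for the dependence of the tail on $\log n$. The form of that equation was suggested by the Derrida–Retaux model [7, 10], although no result about that model is used.

### 1.1. Definitions and notation

Let $(\omega_{n,x})$ be i.i.d. and nonconstant, with $\mathbb Ee^{\beta\omega}<\infty$ for all $\beta\ge0$. Put $\zeta=e^{\beta\omega}/\mathbb Ee^{\beta\omega}$, $\eta=\zeta-1$ and $v=\mathbb E\eta^2$. Let $P$ be the transition operator of simple random walk and $\mathsf p_j=P^j\delta_0$.

A *measure* is a nonnegative summable function $\mu$ on $\mathbb Z^d$ supported on one parity class, and $|\cdot|$ denotes the $\ell^1$ norm. Define
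$$\mu_0=\mu,\qquad \mu_n(x)=\zeta_{n,x}P\mu_{n-1}(x),\qquad \tau_u=\inf\{n:|\mu_n|>u\}.$$
For $\mu=\delta_0$ write $w_n=\mu_n$, $W_n=|w_n|$ and $W=\lim W_n$. Let $Z_n(j,x)$ be the mass at time $n$ produced by $\delta_x$ started at time $j$. Expanding the product of weights along each path gives
$$|\mu_n|-|\mu|=\sum_{j=1}^n\sum_xP^j\mu(x)\,\eta_{j,x}Z_n(j,x).\tag{1.1}$$

Throughout,
$$p=1+\frac2d,\qquad\kappa=\frac4d,\qquad U_n(q)=\mathbb EW_n^q,\qquad U_n=U_n(p).$$
The local limit theorem gives $j\|\mathsf p_j\|_p^p\to a_d:=2^{2/d}\frac d{2\pi}p^{-d/2}$. Times are rounded down. Unless stated otherwise, $q$ lies in a small fixed neighbourhood of $p$.

We use two standard martingale estimates for $1<q\le2$. The first is the von Bahr–Esseen inequality $\mathbb E|\sum d_i|^q\le2\sum\mathbb E|d_i|^q$. The second is that, for predictable $a_i$,
$$\mathbb E\Big|\sum a_i\eta_i\Big|^q\asymp\mathbb E\Big(\sum|a_i|^2\Big)^{q/2},\tag{1.2}$$
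where the upper bound also holds for $a_i$ in a Hilbert space. The terms of (1.1) are martingale differences when ordered by decreasing time.

### 1.2. Main results

We need one result on polymers, due to Junk and Lacoin [12, 13].

**Theorem A.** *Suppose that $\omega$ is bounded above and $\beta=\beta_c<\infty$. Then $W>0$ almost surely, $W_n\to W$ in $L^1$, and $\mathbb P(W>u)\asymp u^{-p}$ as $u\to\infty$.*

For general environments see [14]. We use only the conclusion of Theorem A, which is assumed from now on.

**Theorem 1.** *There is $c_*\in(0,\infty)$ such that, as $n,u\to\infty$ in any manner,*
$$u^p\,\mathbb P(W_n>u)=c_*\exp\Big(-\frac{4\log u}{d\log n}\Big)+o(1).$$
*Moreover, $\mathbb EW_n^{1+2/d}\sim\frac{d+2}4c_*\log n$.*

The constant $c_*$ depends on the environment, but it cancels from the fluctuations. Set
$$b_d=\frac{\kappa}{pa_d}=\frac{8\pi\,p^{d/2-1}}{2^{2/d}d^2},\qquad\Psi(\theta)=b_d\int_0^\infty(e^{i\theta z}-1-i\theta z)\frac{p\,dz}{z^{p+1}}.$$

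**Theorem 2.** *For $f\in C_c^\infty(\mathbb R^d)$ let $f_t=e^{t\Delta/(2d)}f$ and*
$$\mathcal X_n(f)=n^{-d/2}\sum_xf(x/\sqrt n)\,(Z_n(0,x)-1).$$
*Then*
$$\lim_{n\to\infty}\mathbb E\exp\Big(i(\log n)^{2d/(d+2)}\mathcal X_n(f)\Big)=\exp\int_0^1\!\!\int_{\mathbb R^d}\Psi(f_t(x))\,dx\,dt.$$

By linearity the convergence is joint in $f$. The limit is the solution at time one of $\partial_tX=\frac1{2d}\Delta X+\dot{\mathsf L}$, $X_0=0$, where $\dot{\mathsf L}$ is the spectrally positive $p$-stable white noise with exponent $\Psi$. We do not treat the field $\log Z_n$, and the proofs give no rate of convergence.

## 2. Tail probabilities

If $|\mu|=1$ and $\Phi\ge0$ is convex, Jensen's inequality gives $\mathbb E\Phi(|\mu_n|)\le\mathbb E\Phi(W_n)\le\mathbb E\Phi(W)$. By Doob's inequality, uniformly in $|\mu|=1$,
$$\mathbb P(\tau_u<\infty)\le Cu^{-p},\qquad\mathbb P(\inf_n|\mu_n|<\epsilon)\to0\quad(\epsilon\to0).\tag{2.1}$$
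The next lemma is a variant of the overshoot and localization estimates of [13].

**Lemma 3.** *Let $r\ge p$. The following hold uniformly in $|\mu|=1$.*

1. *$\mathbb E[|\mu_{\tau_u}|^r;\tau_u<\infty]\le C_ru^{r-p}$ for $u\ge1$.*
2. *The supremum $\rho_r(\delta)$ of $\mathbb E[|\mu_{\tau_2}|^r;\tau_2<\infty]$ over $\|\mu\|_\infty\le\delta$ tends to $0$ with $\delta$.*
3. *$\mathbb E\|\mu_n\|_\infty\to0$.*

*Proof.* In (1) we may assume $r\ge2$. Let $\Phi(0)=\Phi'(0)=0$ and $\Phi''(x)=x^{r-2}\mathbf 1_{x\le2u}$. Then $\mathbb E\Phi(|\mu_n|)\le Cu^{r-p}$.

Given the past, $\Delta=|\mu_{n+1}|-|\mu_n|$ has variance $vs^2$ and $r$th moment at most $Cs^r$, where $s=\|P\mu_n\|_2$. So $|\Delta|\ge cs$ with probability at least $c$. For $n<\tau_u$ we have $s\le x:=|\mu_n|\le u$, and
$$\Phi(x+\Delta)-\Phi(x)-\Phi'(x)\Delta\ge c(|\Delta|\wedge u)^r.$$
Hence the conditional mean of $|\Delta|^r$ is at most $C$ times the conditional increment of $\Phi(|\mu_n|)$. Summing over $n<\tau_u$ and using (2.1) proves (1).

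For (2), note that $\mathbb P(\tau_2<\infty)\le\mathbb E\big||\mu_\infty|-1\big|\le\mathbb E|W-W_m|+C_m\|\mu\|_2$. Now use (1) and Cauchy–Schwarz. For (3),
$$\mathbb E\|\mu_n\|_\infty\le\mathbb E\|w_n\|_\infty\le C\,\mathbb E\|Pw_n\|_2\le C\,\mathbb E|W_{n+1}-W_n|.\qquad\square$$

Tails will be studied through
$$F_n^u(\mu)=u^{p-1}\mathbb E(|\mu_n|-u)_+,\qquad n\le\infty.$$
These functions increase with $n$, satisfy $F_n^u(\mu)=\mathbb EF_{n-1}^u(\mu_1)$, and give
$$U_n(q)=q(q-1)\int_0^\infty u^{q-p}F_n^u(\delta_0)\frac{du}u.\tag{2.2}$$

For $q\ge p$, $u\ge2$ and $0<\delta<1$, stopping at $\tau_{2u}$ and using Lemma 3 with Hölder's inequality gives
$$U_n(q)\le Cu^{q-p}\log u+C_\delta u^{q-p}F_n^u(\delta_0)^{1-\delta}U_n(q).\tag{2.3}$$
Taking $q=p$ shows that $F_n^u(\delta_0)\ge c$ for $2\le u\le e^{cU_n}$. By (2.2), $F_n^u(\delta_0)$ is smaller than any prescribed constant at some $u\le e^{CU_n}$. Using also the upper bound of Theorem A, we obtain
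$$\mathbb P(W_n>u)\ge cu^{-p}\quad(2\le u\le e^{cU_n}),\qquad U_n(p+c/U_n)\le CU_n.\tag{2.4}$$
In particular, by interpolation,
$$\mathbb EX^p\le CU_n(\mathbb EX)^{c/U_n}\qquad\text{if }0\le X\le W_n.\tag{2.5}$$

Let $\mathcal K$ be the class of translation invariant, nondecreasing, convex functions of measures with $0\le F(\mu)\le C|\mu|^p$, for a fixed large $C$. Convexity on segments $\mu\le\nu$, applied from $\mu\wedge\nu$, gives
$$|F(\mu)-F(\nu)|\le C(|\mu|+|\nu|)^{p-1}|\mu-\nu|.\tag{2.6}$$
So $\mathcal K$ is sequentially compact for pointwise convergence. It contains every $F_n^u$, and stopping at $\tau_{2|\mu|}$ shows that
$$F_n^u(\mu)\le C\widehat H(\mu)\quad\text{for }|\mu|\le u/2,\qquad\widehat H(\mu):=\rho_p(\|\mu\|_\infty/|\mu|)\,|\mu|^p.$$

Call $F$ *harmonic* if it solves the homogeneous Poisson equation $F(\mu)=\mathbb EF(\mu_1)$. Let $H$ be a limit point of $(\log T)^{-1}\int_1^TF_\infty^u\,du/u$ as $T\to\infty$. Then $H\in\mathcal K$ is harmonic and homogeneous of degree $p$, and
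$$c\|\mu\|_\infty^p\le H(\mu)\le C\widehat H(\mu).$$
We set $c_*=(p-1)H(\delta_0)$. The following lemma is proved in the Appendix.

**Lemma 4.** *There is a probability measure $\phi$ with the properties below, where $\mu$ is called $\epsilon$-regular if $\mu/|\mu|$ is within $\epsilon$ of a translate of $\phi$.*

1. *Given $\epsilon,\delta>0$, there are $m,M,c>0$ such that the following holds with probability at least $c$ whenever $|\mu|=1$ and $\|\mu\|_\infty\ge\delta$: the measure $\mu_m$ is $\epsilon$-regular, and $M^{-1}\le|\mu_n|\le M$ for $n\le m$.*
2. *If $D\ge0$ is harmonic, satisfies (2.6) and vanishes at $\phi$, then $D(s\phi)=o(s^p)$ as $s\to\infty$.*

**Lemma 5.** *For each small $\epsilon>0$ there is $K$ with the following property. If $z\ge1$ and $|\mu|=1$, there is a stopping time $\sigma$, bounded in terms of $\epsilon$ and $z$ only, such that*
$$\mathbb ED(\mu_\sigma)\le C\epsilon+C\sup_{z\le s\le Kz}s^{-p}D(s\phi)_+$$
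*for every difference $D$ of two functions in $\mathcal K$ that are bounded by $C\widehat H$ on $\{|\nu|\le Kz\}$.*

*Proof.* Choose $\delta$ with $\rho_p(\delta)\le\epsilon$, and $M$ from Lemma 4. For $j\ge1$ put $z_j=(M/\epsilon)^jz$ and $\tau^j=\tau_{z_j}$. Let $\sigma_0$ be the first time at which $\mu_n$ is $\epsilon$-regular with mass at least $z$. Let $E_j$ be the event that $\tau^j$ is finite, $\tau^j\le\sigma_0$, and $\nu=\mu_{\tau^j}$ satisfies $|\nu|\le z_j/\epsilon$ and $\|\nu\|_\infty\ge\delta|\nu|$.

On $E_j$, with conditional probability at least $c_\epsilon$, we have $\sigma_0<\tau^{j+1}$ and $H(\mu_{\sigma_0})\ge c_\epsilon z_j^p$. Since $H(\mu_n)$ is a nonnegative martingale, $\sum_jz_j^p\mathbb P(E_j)\le C_\epsilon$. Hence $(z_j/\epsilon)^p\mathbb P(E_j)\le\epsilon$ for some $j\le j_0(\epsilon)$. Take $K=(M/\epsilon)^{j_0+1}$ and $\sigma=\sigma_0\wedge\tau^j\wedge m$.

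On $\{\sigma=\sigma_0<\tau^j\}$ use (2.6) and $|\mu_\sigma|^p\le CH(\mu_\sigma)$. The event $\{\sigma=\tau^j\}$ contributes $O(\epsilon)$, by Lemma 3(1) and the choices of $j$ and $\delta$. On the remaining event $\sigma=m$ and $|\mu_m|\le Kz$, so its contribution tends to zero uniformly as $m\to\infty$, by Lemma 3(3). $\square$

The Liouville theorem now follows by the maximum argument of renewal theory [8]. For finite matrices the corresponding tail theorem is Kesten's [16]. Put $\bar F_n^u=\frac1n\sum_{j=n+1}^{2n}F_j^u$, $\bar F_\infty^u=F_\infty^u$, and $g_n(u)=\bar F_n^u(\delta_0)/H(\delta_0)$.

**Proposition 6.** *Every harmonic $F\in\mathcal K$ with $F\le C\widehat H$ is a multiple of $H$. Moreover $g_\infty(u)\to1$, and as $n,u\to\infty$,*
$$\bar F_n^u(\mu)=g_n(u)H(\mu)+o(1)\tag{2.7}$$
*uniformly for $|\mu|$ in compact subsets of $(0,\infty)$.*

*Proof.* Let $\bar c=\sup_sF(s\phi)/H(s\phi)$. Lemma 5 and scaling give $F\le\bar cH$. Choose $s_k$ approaching the supremum such that $s_k^{-p}F(s_k\,\cdot)$ has a limit $F_*$. Lemma 4(2) applies to $\bar cH-F_*$.

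Thus, for any $\epsilon$ and $K$, the ratio $F(s\phi)/H(s\phi)$ is within $\epsilon$ of $\bar c$ on some interval $[z,Kz]$. By Lemma 5 it tends to $\bar c$ as $s\to0$. The same argument applies to the infimum, so $F=\bar cH$.

For bounded $\sigma$ we have $\bar F_n^u(\mu)=\mathbb E\bar F_n^u(\mu_\sigma)+O(1/n)$. All limit points of $\bar F_n^u$ are therefore multiples of $H$. This gives (2.7) pointwise, and Lemma 5 makes it uniform.

Finally, fix $u$ large and apply Lemma 5 to $\pm(F_\infty^{uz}-g_\infty(u)H)$. It gives $|g_\infty(uz)-g_\infty(u)|\le C\epsilon$ for all $z\ge1$. So $g_\infty$ converges, and its limit is $1$ by the definition of $H$. $\square$

**Proposition 7.** *Let $\varepsilon\to0$ along a sequence. Let $N_s\to\infty$, $s>0$, be times with $N_{s'}/N_s\to\infty$ for $s<s'$. Along a subsequence there is a nonincreasing $\ell:(0,\infty)\to[0,\infty]$ such that, at its continuity points,*
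$$\varepsilon U_{N_s}(p-\lambda\varepsilon)\to\frac{pc_*}{\lambda+\ell(s)}\qquad(\lambda>-\ell(s)).\tag{2.8}$$
*If also $0<\ell(s)<\infty$, then $F_{N_s}^u(\mu)=u^{-\varepsilon\ell(s)}H(\mu)+o(1)$ as $u\to\infty$ in any manner, uniformly in $|\mu|=1$.*

*Proof.* The function $G_n(u)=\mathbb E[H(w_{\tau_u});\tau_u\le n]/H(\delta_0)\le1$ increases in $n$ and decreases in $u$. Stop at $\tau_u$ and use (2.7) and Lemma 3(1). As $n,u'\to\infty$, uniformly in $u\ge1$,
$$\frac{F_n^{uu'}(\delta_0)}{H(\delta_0)}-o(1)\le G_n(u)g_n(u')\le\frac{F_{3n}^{uu'}(\delta_0)}{H(\delta_0)}+o(1).\tag{2.9}$$
By Helly's theorem we may assume that $G_{N_s}(e^{x/\varepsilon})\to G(s,x)$ at the continuity points of a function $G$ monotone in each variable.

If $u'\to\infty$ slowly, then $g_n(u')\to1$. So (2.9) shows that $F_{N_s}^{e^{x/\varepsilon}}(\delta_0)/H(\delta_0)$ and $g_{N_s}(e^{x/\varepsilon})$ also tend to $G(s,x)$. Using (2.9) again gives $G(s,x+y)=G(s,x)G(s,y)$ almost everywhere. Hence $G(s,x)=e^{-\ell(s)x}$.

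The last assertion follows from (2.7), (2.9) and the monotonicity of $G_n$. Formula (2.8) follows from (2.2). When $\lambda\le0$, uniform integrability comes from (2.3), applied with $q=p-\lambda'\varepsilon$, $-\ell(s)<\lambda'<\lambda$, and $u=e^{x/\varepsilon}$ for a large fixed $x$. $\square$

## 3. Growth of the critical moment

### 3.1. Outline of the proof

It remains to determine $\ell$. We express $\ell'$ through a quantity $J_q(r,m)$ that decreases in a radius $r$ and increases in a time horizon $m$. The two monotonicities give opposite differential inequalities, and hence an equation for $\ell$. Two rough bounds on $U_n$ are needed before this argument applies.

### 3.2. Tools for the proof

Write $Z(y)=Z_m(0,y)$, and let $\zeta_y=1+\eta_y$ be one more independent layer of weights. Define
$$\mathcal D_{q,m}(h)=\mathbb E\Big(\sum h\zeta Z\Big)^q-\mathbb E\Big(\sum hZ\Big)^q.$$
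Removing the layers of disorder one at a time gives
$$\mathbb E|\mu_N|^q=\mathbb E|(P^k\mu)_{N-k}|^q+\sum_{j=1}^k\mathcal D_{q,N-j}(P^j\mu).\tag{3.1}$$
In particular,
$$\Gamma_q(k,N):=\mathbb E|(\mathsf p_k)_{N-k}|^q=1+\sum_{k<j\le N}\mathcal D_{q,N-j}(\mathsf p_j).\tag{3.2}$$
We put $\Gamma_q(k,N)=1$ for $k>N$.

Our second-order Peyrière measure is
$$\widehat{\mathbb E}_mX=\int_0^1(1-\theta)\,\mathbb E[\eta_0^2Z(0)^2X]\,d\theta.$$
Let $\widetilde Z(y)$ equal $\zeta_yZ(y)$, $(1+\theta\eta_0)Z(0)$ or $Z(y)$, according as $y$ precedes, equals or follows $0$ lexicographically. Inserting the $\zeta_y$ one at a time and using Taylor's formula gives, for finitely supported $h$,
$$\mathcal D_{q,m}(h)=q(q-1)\sum_xh(x)^2\,\widehat{\mathbb E}_m\Big(\sum_yh(x+y)\widetilde Z(y)\Big)^{q-2}.\tag{3.3}$$
Set
$$S_r=\sum_{y\text{ even},\ \|y\|_\infty\le r}\widetilde Z(y),\qquad J_q(r,m)=q(q-1)\widehat{\mathbb E}_mS_r^{q-2}.$$
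Note that $\mathcal D_{q,m}(h)\le J_q(0,m)\|h\|_q^q\le CU_m(q)\|h\|_q^q$.

**Lemma 8.**

1. *$J_q(r,m)$ decreases in $r$ and increases in $m$.*
2. *If $r\le R$ and $m\le m'$, then $J_q(r,m)-J_q(R,m)\le C\big(J_q(r,m')-J_q(R,m')\big)$.*
3. *If $h$ is supported in a cube of side $R$, then $\mathcal D_{q,m}(h)\ge\|h\|_q^qJ_q(R,m)$.*
4. *With $E=CU_m(q)\Lambda^{-1/2}$,*
$$J_q(\Lambda\sqrt j,m)-E\le\frac{\mathcal D_{q,m}(\mathsf p_j)}{\|\mathsf p_j\|_q^q}\le J_q(\sqrt j/\Lambda,m)+E.$$
*The upper bound holds for $\Lambda\ge2$, and the lower bound if also $\Lambda\ge\log j$.*

*Proof.* Part (1) follows from the joint convexity of $(a,S)\mapsto a^2S^{q-2}$, familiar from $\Phi$-entropies [4].

For (2), condition on $\theta$, the extra layer and the weights up to time $m$. By (2.1), with probability at least $1/4$, each of $Z(0)$, $S_r$ and $S_R-S_r$ changes by at most a constant factor between horizons $m$ and $m'$. On that event $Z(0)^2(S_r^{q-2}-S_R^{q-2})$ decreases by at most a constant factor.

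For (3), let $\Sigma(x)$ be the inner sum in (3.3), restricted to the support of $h$. Then $\|\Sigma\|_q\le\|h\|_qS_R$, and Hölder's inequality gives $\sum h^2\Sigma^{q-2}\ge\|h\|_q^2\|\Sigma\|_q^{q-2}$.

The lower bound in (4) follows by truncating $\mathsf p_j$, which changes $\mathcal D$ by at most $CU_m(q)e^{-c\Lambda^2}$. The upper bound is immediate if $j<\Lambda^2$. Otherwise the local limit theorem gives $\mathsf p_j(x+y)\ge(1-C\Lambda^{-1/2})\mathsf p_j(x)$ for $|x|\le C\sqrt{j\log\Lambda}$ and even $y$ with $\|y\|_\infty\le\sqrt j/\Lambda$. The other $x$ carry a fraction $O(1/\Lambda)$ of $\|\mathsf p_j\|_q^q$. Now use (3.3). $\square$

**Lemma 9.** *Let $u\to\infty$, $m\le N$, $\Lambda\ge u^{2d}$ and $q=p+O(1/u)$. Assume that $U_N(q+c/u)=O(u)$ for some $c>0$, and that $m^{p-q}=O(1)$. Then*
$$(1-o(1))\,\Gamma_q(m\Lambda,N)\le\frac{U_N(q)}{U_m(q)}\le\Gamma_q(m/\Lambda,N)+o(1).$$

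*Proof.* For the lower bound we may assume $k=m\Lambda<N$. Average out the weights at times in $(m,k]$, and discard the part of $w_m$ outside $|x|\le u\sqrt m$. The discarded mass has mean $O(e^{-cu^2})$, so its $L^q$ norm tends to zero by interpolation. For the remaining $x$ we have $|P^{k-m}\delta_x-\mathsf p_k|\le Cu\Lambda^{-1/2}$. Minkowski's inequality gives
$$\|W_N\|_q/\|W_m\|_q\ge(1-o(1))\Gamma_q(k,N)^{1/q}-Cu\Lambda^{-1/2}\|W_N\|_q,$$
and the last term tends to zero.

For the upper bound we use a Green function quadratic form, as in [3]. The conditional increment of $\sum_{l\ge j}\|P^lw_n\|_2^2$ is
$$-\|P^jw_n\|_2^2+v\|Pw_n\|_2^2\sum_{l\ge j}\|\mathsf p_l\|_2^2.$$
Thus $\sum_{i<n}\|P^jw_i\|_2^2$ is dominated in mean, at bounded stopping times, by $Cj^{1-d/2}(1+\langle W\rangle_n)$. Lenglart's inequality and (1.2) give
$$\mathbb E\Big(\sum_{i<m}\|P^jw_i\|_2^2\Big)^{q/2}\le Cj^{(1-d/2)q/2}U_m(q).$$
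Since $\|h\|_q^q\le|h|^{2-q}\|h\|_2^{2q-2}$, the inequalities of Hölder and Doob yield
$$\frac1m\sum_{i<m}\mathbb E\|P^jw_i\|_q^q\le CU_m(q)\,j^{-(q-1)d/2}(j/m)^{q-1}.$$
Now use $U_N(q)\le U_{N+i}(q)$, apply (3.1) to $\mu=w_i$ with $k=m/\Lambda$, and average over $i<m$. We get
$$U_N(q)\le U_m(q)\Big(\Gamma_q(k,N)+CU_N(q)k^{(p-q)d/2}\Lambda^{1-q}\Big).\qquad\square$$

### 3.3. Two rough bounds

**Lemma 10.** *For large $n$ we have $U_n\ge c\log n$ and $U_{n\exp(CU_n)}\ge2U_n$.*

*Proof.* Put $u=U_n$, which tends to infinity, and $n'=n(e^u\log n)^A$ with $A$ large. We claim that $U_{n'}\ge2u$. Otherwise let $N>n'$ be the first time with $U_N\ge3u$. Since $U_N\le U_1U_{N-1}$, we have $U_N\le Cu$.

By (2.4), Lemma 9 applies with $q=p+c/u$ and $\Lambda=u^{2d}\log n$. It gives $\Gamma_q(k,N)\le C$ for $k=n\Lambda$. Put $k'=n'/\Lambda$. By Lemma 8, the ratio $\mathcal D_{q,N-j}(\mathsf p_j)/\|\mathsf p_j\|_q^q$ at any $j>k'$ exceeds its value at any $j\in(k,ke^u]$ by at most $Cu\Lambda^{-1/2}$. Therefore
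$$\Gamma_p(k',N)-1\le\Gamma_q(k',N)-1\le C\frac{\sum_{j>k'}\|\mathsf p_j\|_q^q}{\sum_{k<j\le ke^u}\|\mathsf p_j\|_q^q}+o(1)\le Ce^{-cA}+o(1).$$
Lemma 9 with exponent $p$ then gives $U_N<3u$, a contradiction.

Iterate $n\mapsto n'$. The successive values $L_i$ of $\log n$ and $u_i$ of $U_n$ satisfy $u_{i+1}\ge2u_i$ and $L_{i+1}\le\frac32L_i+Au_i$. Hence $L_{i+1}\le Cu_i$, and both assertions follow. $\square$

**Lemma 11.** *For every $A$ there are arbitrarily large $n$ with $U_{nU_n^A}\le2U_n$.*

*Proof.* Otherwise iteration gives $U_n\ge\exp(c\sqrt{\log n})$ for large $n$. Let $m$ be large and $k=\exp(\log^3m)$. Let $\nu$ be the uniform probability on one parity class of $\{|x|\le\sqrt k\}$.

With $j=\lfloor\sqrt k\rfloor$ and the appropriate parity, $P^kw_j\ge cW_j\nu$. Convexity and harmonicity give $H(\delta_0)\ge\mathbb EH(P^kw_j)$, so
$$H(\nu)\le C/U_j\le C\exp(-c\log^{3/2}m).$$
We show that $H(\nu)\ge m^{-C}$, which is a contradiction.

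By (2.1) and Doob's inequality, with probability at least $1/2$ every $\nu_i$, $i\le k$, gives mass at least $c$ to $\{|x|\le C\sqrt k\}$. Suppose that this holds at a multiple $i$ of $m$, and that $\|\nu_i\|_\infty<1$. Some residue class modulo $2m+1$ in this ball carries mass $cm^{-d}$, even after discarding sites of mass below $k^{-d}$.

During the next $m$ steps the sites of this class evolve independently. By (2.4), site $x$ produces an atom of mass at least one with probability at least $m^{-C}\nu_i(x)^p$. By Hölder's inequality these probabilities sum to at least $m^{-C}/k$. Summing over the $k/m$ time slots gives $\mathbb P(\exists i:\|\nu_i\|_\infty\ge1)\ge m^{-C}$. Optional stopping gives $H(\nu)\ge m^{-C}$. $\square$

### 3.4. The differential equation

**Proposition 12.** *Let $n\to\infty$ along a sequence and $u=U_n$. Suppose that $T/\log u\to\infty$, $T=O(u)$ and $U_{ne^T}=O(u)$. Put $N_s=ne^{sT}$. Then, for $0<s<s'$,*
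$$U_{N_{s'}}-U_{N_s}=\frac{pc_*}\kappa(s'-s)T+o(u).$$

*Proof.* Take $\varepsilon\sim pc_*/u$ and $\Lambda=u^{2d}$. Pass to a subsequence on which Proposition 7 holds and $dT\varepsilon/2\to\alpha\ge0$. Then $\ell\le1$ and $\ell(0+)>0$. Write $q=p-\lambda\varepsilon$.

*Step 1: Monotonicity in the radius.* By Lemma 10, $\log N_s=O(u)$. For continuity points $s<s'$ of $\ell$ and $\lambda>-\ell(s')$, Lemma 9 and (2.8) give
$$\Gamma_q(N_s,N_{s'})\to\frac{\lambda+\ell(s)}{\lambda+\ell(s')}.$$
Subtract this at two values of $s$. Use (3.2), Lemma 8(4) and $\|\mathsf p_j\|_q^q\sim a_dj^{-1+\lambda\varepsilon d/2}$. The errors $E$ sum to $O(Tu\Lambda^{-1/2})=o(1)$.

Since $J_q$ is monotone, it follows that $\ell$ is locally Lipschitz and that, with $\varrho=-\ell'$,
$$a_dTn^{\lambda\varepsilon d/2}J_q(\sqrt{N_s},N_{s'})\to\frac{e^{-\alpha\lambda s}\varrho(s)}{\lambda+\ell(s')}\tag{3.4}$$
at continuity points $s<s'$ of $\varrho$. The right side must be nonincreasing in $s$. Letting $\lambda$ decrease to the end of its range gives, at continuity points,
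$$\varrho(s')\le\varrho(s)e^{-\alpha\ell(s')(s'-s)}.\tag{3.5}$$

*Step 2: Radius and horizon on the same scale.* Let $s$ be a continuity point of $\varrho$ with $\ell(s)>0$. Put $m=N_s$ and suppose $\log(r^2/m)=o(T)$. Lemma 8(2) gives
$$0\le J_q(\sqrt{N_{s-\delta}},m)-J_q(r,m)\le C\big(J_q(\sqrt{N_{s-\delta}},N_{s+2\delta})-J_q(\sqrt{N_{s+\delta}},N_{s+2\delta})\big).$$
Use (3.4) and let $\delta\to0$. For $\lambda>-\ell(s)$ we obtain
$$a_dTm^{\lambda\varepsilon d/2}J_q(r,m)\to\frac{\varrho(s)}{\lambda+\ell(s)}.\tag{3.6}$$
Define the measure $\Pi=a_dTp(p-1)S_r^{p-2}\,\widehat{\mathbb P}_m$. By (3.6), the image of $\Pi$ under $X=\varepsilon\log(S_r/m^{d/2})$ converges to $\varrho(s)e^{-\ell(s)x}dx$ on $(0,\infty)$. Comparing (3.6) at $r$ and $3r$ also shows that $S_{3r}/S_r\to1$ in $\Pi$-measure.

*Step 3: Monotonicity in the horizon.* Take $r=\Lambda\sqrt m$ and $R=\sqrt{N_{s'}}$ with $s'>s$. We claim that $O=S_R-S_{3r}$ satisfies
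$$\Pi(O>2R^de^{\delta/\varepsilon})\to0\qquad\text{for each }\delta>0.$$
The left side is at most $CT\,\mathbb E[Z(0)^p;O>2R^de^{\delta/\varepsilon}]$. Let $Z'$ be the contribution to $Z(0)$ of paths staying in $[-r,r]^d$, and $O'$ the contribution to $O$ of paths avoiding that cube. These are independent, and
$$\mathbb EO'\le CR^d,\qquad\mathbb E(Z(0)-Z')+R^{-d}\mathbb E(O-O')\le Ce^{-c\Lambda^2}.$$
Markov's inequality and (2.5) give the bound $CTu\,e^{-c_\delta u}$, proving the claim.

Consequently $S_R/S_r\to1$ in $\Pi$-measure on $\{X>\alpha(s'-s)+2\delta\}$. For $\lambda>0$ this gives
$$\liminf a_dTm^{\lambda\varepsilon d/2}J_q(R,m)\ge\frac{\varrho(s)e^{-\alpha(\lambda+\ell(s))(s'-s)}}{\lambda+\ell(s)}.$$
Bound $J_q(R,m)$ by $J_q(R,N_{s'+1})$, apply (3.4), and let $\lambda\to\infty$. At continuity points,
$$\varrho(s')\ge\varrho(s)e^{-\alpha\ell(s)(s'-s)}.\tag{3.7}$$
This is trivial if $\ell(s)=0$.

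*Step 4: Integration.* Inequalities (3.5) and (3.7) say that $\ell''+\alpha\ell\ell'=0$ on $(0,\infty)$. If $\alpha=0$, the bounded function $\ell$ is constant. If $\alpha>0$, Lemma 10 gives $\ell(\infty)=0$, so $\ell'=-\alpha\ell^2/2$. In both cases $\ell>0$ and $(1/\ell)'=\alpha/2$. Since $U_{N_s}\sim u/\ell(s)$, the proposition follows. $\square$

*Proof of Theorem 1.* Put $V(L)=U_{e^L}$, $\gamma=pc_*/\kappa$ and $\theta=1/(2\gamma)$. Call $(L,T)$ *good* if
$$A\log V(L)\le T\le\theta V(L),\qquad V(L+T)\le2V(L).$$
Lemma 11 supplies good pairs with $L$ arbitrarily large. If $A$ and $L$ are large, Proposition 12 shows that a good pair is followed by the good pair
$$L'=L+T,\qquad T'=\min(4T,\theta V(L')).$$
At each step $V$ at most doubles, so eventually $T=\theta V(L)$ at every step. Summing the increments from Proposition 12 gives $V(L)\sim\gamma L$, the stated moment asymptotic.

Now apply Proposition 7 with $\varepsilon=1/\log n$ and $N_s=n^s$. Necessarily $\ell(s)=\kappa/s$, so
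$$F_n^u(\mu)=u^{-\kappa/\log n}H(\mu)+o(1)\tag{3.8}$$
as $n,u\to\infty$, uniformly in $|\mu|=1$. Difference quotients in $u$ give the tail. $\square$

We may now take $T=\log n$ and $s=1$ in (3.6). With $L=\log m$, $q=p-\lambda/L$, $\lambda\ge0$ and $\log r\sim L/2$, it becomes
$$m^{(p-q)d/2}J_q(r,m)\sim\frac{\kappa}{a_dL(\lambda+\kappa)}.\tag{3.9}$$

## 4. Stable fluctuations

We first find the tail of the mass produced by one space-time block. We then show that $\mathcal X_n(f)$ is close to a sum over independent blocks.

**Lemma 13.** *For every $A>0$, all large $m$, $|\mu|=1$ and $u\ge1$,*
$$\mathbb E[|\mu_{\tau_u}|^p;\tau_u\le m]\le C_A\Big(u^{-A}+\frac{\mathbb E|\mu_{2m}|^p-1}{\log m}\Big).$$

*Proof.* Let $T_0=0$, and let $T_{j+1}$ be the first time after $T_j$ at which the mass exceeds $2|\mu_{T_j}|$. Choose $\delta$ with $\rho_{p+A}(\delta)\le1/2$. Let $\sigma$ be the first $T_j$ with $\|\mu_{T_j}\|_\infty>\delta|\mu_{T_j}|$. Then
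$$\sum_j\mathbb E[|\mu_{T_j}|^{p+A};T_j\le\sigma,\ T_j<\infty]\le2,$$
so $\{\tau_u\le\sigma\}$ contributes at most $Cu^{-A}$. By Lemma 3(1), the rest is at most $C\,\mathbb E[|\mu_\sigma|^p;\sigma\le m]$. Following only the largest atom of $\mu_\sigma$ gives
$$\mathbb E|\mu_{2m}|^p-1\ge c\,\mathbb E(|\mu_{2m}|-2)_+^p\ge c\,\mathbb E[|\mu_\sigma|^p;\sigma\le m]\;\mathbb E(\delta W_m-2)_+^p.$$
The last factor is at least $c_\delta\log m$. $\square$

**Lemma 14.** *Let $L\sim\log m$ and let $Q$ be a cube of side comparable to $L^{20}\sqrt m$. Let $\mu$ be the uniform probability on one parity class of $Q$, and $\mathsf e=m\|\mu\|_p^p$. Then $\mathbb P(|\mu_m|>u)\le C\mathsf eL^{-2}u^{-p}$ for $u\ge L$, and*
$$\mathbb P(|\mu_m|>u)\sim b_d\,\mathsf eL^{-2}u^{-p}\qquad\text{if }u\ge L^3\text{ and }\log u=o(L).$$

*Proof.* Fix $\theta>0$ and $\lambda\ge0$, and put $q=p-\lambda/L$. For $j\le\theta m$, the measure $P^j\mu$ is asymptotically constant on its parity class at distance more than $L^2\sqrt m$ inside $Q$. The other sites carry a fraction $O(L^{-18})$ of $\|P^j\mu\|_q^q$. Use (3.3) for an upper bound, and Lemma 8(3), after truncation to the doubled cube, for a lower bound. By (3.1) and (3.9),
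$$\mathbb E|\mu_{\theta m}|^q-1\sim\frac{\theta\mathsf e\kappa}{a_dL(\lambda+\kappa)}.\tag{4.1}$$
Since $\mathsf e\asymp L^{-40}$, Lemma 13 gives the first assertion. It also gives $\mathbb E[|\mu_\tau|^p;\tau\le\theta m]=O(\mathsf eL^{-2})$ for $\tau=\tau_L$.

Put $B(\theta)=\mathbb E[H(\mu_\tau);\tau\le\theta m]$. Overshoots above $L^{3/2}$ are negligible by Lemma 3(1). Applying (3.8) at time $\tau$ gives, for $\theta<\theta'$ and uniformly in $u\ge L^2$,
$$F_{\theta m}^u(\mu)-o(\mathsf eL^{-2})\le u^{-\kappa/L}B(\theta)\le F_{\theta'm}^u(\mu)+o(\mathsf eL^{-2}).\tag{4.2}$$
The left side of (4.1) equals
$$q(q-1)\int_0^\infty u^{q-2}\big(\mathbb E(|\mu_{\theta m}|-u)_+-(1-u)_+\big)du.$$
The integrand is nonnegative. Comparison with (4.1) for arbitrarily large $\lambda$ shows that $u\le L^2$ contributes $o(\mathsf e/L)$. Integrating (4.2) with $\lambda=1$ and letting $\theta'\downarrow\theta$ therefore gives
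$$B(\theta)\sim\frac{\theta\mathsf e\kappa}{p(p-1)a_dL^2}.$$
Insert this in (4.2) and take difference quotients in $u$. $\square$

From now on $L=\log n$. A *$k$-box* is a space-time box of duration at most $k$ and spatial side $\lceil\sqrt k\rceil$. For such a box put $\mathcal Q(B)=(\sum_{b\in B}Z(b)^2)^{1/2}$, where the partition functions end at a common time at most $2n$ steps later. By Jensen's inequality, $\|\mathcal Q(B)\|_q$ increases with that time.

**Lemma 15.** *If $q<p$ is close enough to $p$, then $\|\mathcal Q(B)\|_q\le Ck^{d/2}$. For each fixed $A$ and large $n$, moreover, $\|\mathcal Q(B)\|_q\le k^{d/2}/L$ when $nL^{-A}\le k\le n$.*

*Proof.* Order the sites by decreasing time, let $d_bX$ be the martingale differences of $X$, and put
$$\mathcal SX=\Big(\sum_b\mathbb E\big[|d_bX|\,\big|\,\text{past}\big]^2\Big)^{1/2}.$$
This operator is sublinear. It is bounded on $L^s$ for $1<s<\infty$, by the inequalities of Burkholder and Stein.

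Treat the two parity classes separately. For an $i$-box $B'$, let $\mu$ be $\mathsf p_{d^2i}$ centred at its base, and $X=|\mu_{4n}|$. By (1.1), after increasing the horizon, $\mathcal Q(B')\le Ci^{d/2}\mathcal SX$. This proves the first bound.

For the second, divide $B$ into $M\asymp L^{30}$ boxes of scale $i$, so that $i^{d/2}\asymp k^{d/2}M^{-1/p}$. By (3.2), Lemma 8(4) and (3.9), $\mathbb E|\mu_{8n}|^p-1=O(L^{-1}\log L)$. Lemma 13 then gives $\mathbb E(X-L)_+^q=O(L^{-2}\log L)$.

Split $X=X\wedge L+(X-L)_+$. Estimate the first parts in $L^2$, and the second parts by subadditivity of $x^{q/2}$. This gives
$$k^{-d/2}\|\mathcal Q(B)\|_q\le CM^{1/2-1/p}L+CM^{1/q-1/p}(L^{-2}\log L)^{1/q}.$$
Since $p\le5/3$, the right side is $o(1/L)$ when $q$ is close to $p$. $\square$

*Proof of Theorem 2.* Put $\nu=n^{-d/2}f(\cdot/\sqrt n)$ and $h(j,x)=P^j\nu(x)$. For a time interval $I=(s,t]$ define
$$\mathcal X^I=\sum_{a\in I\times\mathbb Z^d}h(a)\eta_aZ_t(a).$$
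Thus $\mathcal X_n(f)=\mathcal X^{(0,n]}$. Bisect $(0,n]$ repeatedly until the intervals have length $m\asymp nL^{-200}$, and call this final family $\mathcal I$.

*Step 1: Decoupling in time.* We claim that
$$\Big\|\mathcal X_n(f)-\sum_{I\in\mathcal I}\mathcal X^I\Big\|_1=o(L^{-2/p}).\tag{4.3}$$
The difference is the sum, over all bisections $I\cup I'$, of
$$R=\mathcal X^{I\cup I'}-\mathcal X^I-\mathcal X^{I'}=\sum_{a\in I\times\mathbb Z^d}\ \sum_{b\in I'\times\mathbb Z^d}V(a)\eta_a\,\mathsf p(a,b)\,\eta_bZ(b).$$
Here $\mathsf p(a,b)$ is the transition probability of the walk, and $V(a)$ is the signed mass arriving at $a$ when only the weights in $I$ are used. Thus $|V(a)|$ is at most $Cn^{-d/2}$ times a time-reversed partition function.

Fix a small $\epsilon>0$. Let $R'$ be the part of $R$ with $a$ in the cylinder $\{|x|\le L^\epsilon\sqrt n\}$. The variables $R$ and $R'$ have the same conditional mean given the weights in this cylinder. That mean differs from $R$ by $O(e^{-cL^{2\epsilon}})$ in $L^1$, because only paths leaving the cylinder contribute to the difference. So it suffices to bound $\|\sum R'\|_q$.

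Two applications of (1.2) give
$$\mathbb E|R'|^q\le C\,\mathbb E\Big(\sum_{a,b}V(a)^2\mathsf p(a,b)^2Z(b)^2\Big)^{q/2}.$$
Group the $a$ into $k$-boxes at time distance about $k$ from the bisection point, and the $b$ into $k'$-boxes in the same way, with $k,k'$ dyadic. There are $O(L^{d\epsilon}(n/k)^{d/2})$ boxes of the first kind. For each of them, the sum of $\max\mathsf p(a,b)^q$ over boxes of the second kind is at most $CK^{-qd/2}(K/k')^{d/2}$, where $K=k\vee k'$.

Put $\vartheta=(q-1)d/2$. Subadditivity, independence of the two intervals and Lemma 15 give
$$\mathbb E|R'|^q\le CL^{d\epsilon}\sum_{k,k'\le2|I|}\Big(\frac{k\wedge k'}n\Big)^{\vartheta}(\chi_k\chi_{k'})^q\le CL^{d\epsilon-2q}\Big(\frac{|I|}n\Big)^\vartheta.$$
Here $\chi_k=1/L$ if $k\ge nL^{-A}$, $\chi_k=C$ otherwise, and $A$ is large.

The variables $R'$ in one generation of bisections are independent and centred, and there are $O(\log L)$ generations. Hence
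$$\Big\|\sum R'\Big\|_q\le C(\log L)\,L^{-2+(d\epsilon+200(1-\vartheta))/q}.$$
As $q\uparrow p$ we have $\vartheta\uparrow1$. Since $2>2/p$, this proves (4.3).

*Step 2: Decoupling in space.* Tile $\mathbb Z^d$ by cubes $Q$ of even side comparable to $L^{20}\sqrt m$. A *block* $D$ is one space-time parity class of $I\times Q$, with $I=(s,t]\in\mathcal I$. Let $h_D$ be a value of $h$ on $D$. Define
$$Y_D=\sum_x(Z_t(s,x)-1),\qquad Y_D'=\sum_{a\in D}\eta_a\,\mathbb E[Z_t(a)\mid\omega|_D],$$
where $x$ runs over the sites of $Q$ of the corresponding parity. The $Y_D'$ are independent.

Expand $Y_D$ by (1.1) and apply the von Bahr–Esseen inequality. Sites within $L^2\sqrt m$ of the boundary of $Q$ form a fraction $O(L^{-18})$, and each contributes $O(U_m)=O(L)$. The other sites are negligible, by Gaussian bounds and (2.5). Thus
$$\mathbb E|Y_D-Y_D'|^p\le C|D|L^{-10}.$$
Since $f$ is smooth, $\|h-\sum h_D\mathbf 1_D\|_p=O(L^{-80})$, while $\|h\|_p=O(1)$. The same argument gives
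$$\mathbb E\Big|\sum_I\mathcal X^I-\sum_Dh_DY_D'\Big|^p\le CL^{-10}.$$
Both errors are negligible on the scale $L^{-2/p}$. It remains to find the limit of $\prod_D\mathbb Ee^{i\theta_DY_D}$, where $\theta_D=L^{2/p}h_D$.

*Step 3: The limit.* Write $\mathbb Ee^{i\theta Y}-1=\mathbb E(e^{i\theta Y}-1-i\theta Y)$. Since $\mathbb E|Y_D|^p\le C|D|L$, the range $|Y_D|\le L^3|Q|$ contributes at most
$$C(|\theta_D|L^3|Q|)^{2-p}|\theta_D|^p|D|L=o(|D||h_D|^p).$$
This range contains all negative values of $Y_D$.

Above it, Lemma 14 gives $\mathbb P(Y_D>y)\le C|D|L^{-2}y^{-p}$, with asymptotic constant $b_d$ when $y\asymp n^{d/2}L^{-2/p}$. Integration by parts gives
$$\mathbb Ee^{i\theta_DY_D}-1=|D|\big(\Psi(h_D)+o(|h_D|^p)\big),$$
uniformly when $n^{d/2}|h_D|$ is bounded below. It gives the bound $C|D||h_D|^p$ in all cases.

Finally, $pd/2=1+d/2$, and $n^{d/2}h(nt,\sqrt nx)\to f_t(x)$ with Gaussian domination. Hence $\sum_D|D|\Psi(h_D)\to\int_0^1\!\int\Psi(f_t(x))\,dx\,dt$, which completes the proof. $\square$

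## Appendix: Proof of Lemma 4

Choose $0<\zeta_-<1<\zeta_+$ in the support of $\zeta$. Let $V=\zeta_+$ on $[-l,l]^d$ and $V=\zeta_-$ elsewhere, and let $\mathsf K=(VP)^2$ act on $\ell^1$ of the even sites. This operator is nonnegative, irreducible and aperiodic, and it is a finite rank perturbation of $\zeta_-^2P^2$. For large $l$ its spectral radius $\chi$ exceeds $1$. The Perron–Frobenius theorem for quasi-compact operators gives
$$\chi^{-j}\mathsf K^j\mu\to\langle\psi,\mu\rangle\phi$$
in operator norm. Here $\phi$ is a positive probability, $\psi$ is positive and bounded, and $\langle\psi,\phi\rangle=1$.

For (1), assume $\mu(0)\ge\delta$ and take $m=2j$ large. Write $\mu=\mu'+\mu''$, where $\mu'$ is the restriction to $\|x\|_\infty\le l+m$. With a positive probability independent of $\mu$, all weights with $n\le m$ and $\|x\|_\infty\le l+2m$ are so close to $V$ that $|\mu_m'-\mathsf K^j\mu'|\le1$, and those outside $[-l,l]^d$ are below $1$.

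The mass of $\mu''$ cannot reach $[-l,l]^d$ by time $m$. Conditionally on this event, $(|\mu_n''|)_{n\le m}$ is therefore a supermartingale, and it stays below $2$ with probability at least $1/2$. Since $\langle\psi,\mu'\rangle\ge\delta\psi(0)$ and $\chi>1$, the measure $\mu_m$ is then $\epsilon$-regular if $j$ is large. The intermediate masses are bounded above and below in terms of $m$ and $\delta$.

For (2), continuity and harmonicity show that the zero set of $D$ is preserved by $\mu\mapsto V'P\mu$, for every $V'$ with values in $\{\zeta_-,\zeta_+\}$. Take an even $y\notin[-l,l]^d$. Obtain $\mathsf K_y$ from $\mathsf K$ by raising the weight at $y$ in the second step to $\zeta_+$. For each $i\ge0$,
$$\chi^{-i(j+1)}(\mathsf K^j\mathsf K_y)^i\phi\to(1+t_y)^i\phi\quad(j\to\infty),\qquad t_y=\Big(\frac{\zeta_+}{\zeta_-}-1\Big)\phi(y)\psi(y).$$
The numbers $t_y$ are positive and tend to $0$ as $|y|\to\infty$. Applying further powers of $\mathsf K$, we see that the distance from $s\phi$ to the zero set is $o(s)$. Now (2.6) gives $D(s\phi)=o(s^p)$. $\square$

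## References

[1] J. Barral, A. Kupiainen, M. Nikula, E. Saksman and C. Webb. Basic properties of critical lognormal multiplicative chaos. *Ann. Probab.* 43 (2015), 2205–2249.

[2] D. Buraczewski. On tails of fixed points of the smoothing transform in the boundary case. *Stochastic Process. Appl.* 119 (2009), 3955–3961.

[3] P. Carmona and Y. Hu. Strong disorder implies strong localization for directed polymers in a random environment. *ALEA* 2 (2006).

[4] D. Chafaï. Entropies, convexity, and functional inequalities. *J. Math. Kyoto Univ.* 44 (2004).

[5] F. Comets and N. Yoshida. Directed polymers in random environment are diffusive at weak disorder. *Ann. Probab.* 34 (2006).

[6] C. Cosco, S. Nakajima and M. Nakashima. Law of large numbers and fluctuations in the sub-critical and $L^2$ regions for SHE and KPZ equation in dimension $d\ge3$. *Stochastic Process. Appl.* 151 (2022).

[7] B. Derrida and M. Retaux. The depinning transition in presence of disorder: a toy model. *J. Stat. Phys.* 156 (2014).

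[8] P. Erdős, W. Feller and H. Pollard. A property of power series with positive coefficients. *Bull. Amer. Math. Soc.* 55 (1949).

[9] Y. Gu, L. Ryzhik and O. Zeitouni. The Edwards–Wilkinson limit of the random heat equation in dimensions three and higher. *Comm. Math. Phys.* 363 (2018).

[10] Y. Hu, B. Mallein and M. Pain. An exactly solvable continuous-time Derrida–Retaux model. *Comm. Math. Phys.* 375 (2020).

[11] S. Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.

[12] S. Junk and H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

[13] S. Junk and H. Lacoin. The tail distribution of the partition function for directed polymers in the weak disorder phase. arXiv:2405.04335.

[14] S. Junk and H. Lacoin. Coincidence of critical points for directed polymers for general environments and random walks. arXiv:2502.04113.

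[15] S. Junk and H. Lacoin. Local limit theorem for directed polymers in a random environment in the full weak disorder regime. arXiv:2611.02998.

[16] H. Kesten. Random difference equations and renewal theory for products of random matrices. *Acta Math.* 131 (1973).

[17] H. Lacoin. The localization transition for the directed polymer in a random environment is smooth. arXiv:2505.13382.

[18] D. Lygkonis and N. Zygouras. Edwards–Wilkinson fluctuations for the directed polymer in the full $L^2$-regime for dimensions $d\ge3$. *Ann. Inst. Henri Poincaré Probab. Stat.* 58 (2022).
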